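\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Lam}{\Lambda}
\newcommand{\ol}{\overline}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\title{The cohomological Hasse principle over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kato's cohomological Hasse principle asserts that a complex of Galois cohomology groups attached to a smooth proper variety is exact in positive degrees. We show that over any perfect field, and for any coefficients prime to the characteristic, it holds in all dimensions if and only if it holds for curves. The proof uses neither weights nor the Bloch--Kato conjecture. It rests on a description of the top cohomology of a function field in terms of Jacobians. As an application we obtain the principle, in its version for Galois coinvariants, over all Hilbertian fields and over all Galois extensions of $\Q$ other than $\ol\Q$.
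\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $C$ be a smooth projective curve over a finite field $k$. The Hasse principle for the Brauer group of $k(C)$ says that the residue map
\begin{equation}\label{eq.BHN}
H^2(k(C),\Z/n(1))\to \bigoplus_{x\in C_{(0)}}H^1(k(x),\Z/n)
\end{equation}
is injective. Here and below $X_{(a)}$ is the set of points of dimension $a$ on a scheme $X$. Kato \cite{K} extended \eqref{eq.BHN} to a complex attached to any variety $X$ over $k$, with the groups $H^{a+1}(k(x),\Z/n(a))$, $x\in X_{(a)}$, in degree $a$. He conjectured that it is exact in positive degrees when $X$ is smooth and proper. Kerz and Saito \cite{KS} proved this for $n$ invertible in $k$.

Kato's complex has analogues over every field, and their exactness depends on the field. It fails over $\mathbb C$, $\mathbb R$ and $\Q_p$, for instance. The known proofs in arbitrary dimension use the weights of Frobenius, and so they do not tell us which property of the field is responsible. The purpose of this paper is to identify that property.

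Let $k$ be a perfect field with absolute Galois group $G$, let $n$ be invertible in $k$, and put $\Lam=\Z/n$. For a variety $X$ over $k$ and $x\in X_{(a)}$ write
\[
M(x)=H^a(k(x)\otimes_k\ol k,\Lam(a)).
\]
The residue maps define a complex of discrete $\Lam[G]$-modules
\begin{equation}\label{eq.C}
C_*(X):\quad \cdots\to\bigoplus_{x\in X_{(2)}}M(x)\to\bigoplus_{x\in X_{(1)}}M(x)\to\bigoplus_{x\in X_{(0)}}M(x).
\end{equation}
This complex is unchanged by purely inseparable extensions, so nothing is lost by taking $k$ perfect. A \emph{coefficient functor} is a right exact functor $T$ from discrete $\Lam[G]$-modules to abelian groups which commutes with direct sums. The associated Kato homology is
\[
KH_a(X,T)=H_a\big(T(C_*(X))\big).
\]
Kato's complex over a finite field is the case $T=H^1(k,-)$. We prove:

\begin{theo}\label{thm.main.intro}
For any perfect field $k$ and any coefficient functor $T$, the following are equivalent.
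\begin{itemize}
\item[(a)] $KH_1(C,T)=0$ for every smooth projective curve $C$ over $k$.
\item[(b)] $KH_a(X,T)=0$ for every smooth proper variety $X$ over $k$ and every $a>0$.
\end{itemize}
\end{theo}

Curves are not assumed to be geometrically connected. Two choices of $T$ are of particular interest. The first gives complexes of the shape considered by Kato.

\begin{coro}\label{cor.cd}
Assume $\mathrm{cd}_\ell(k)\le c$ for all primes $\ell\mid n$, and let $A$ be a finite $\Lam[G]$-module. The complex
\[
\cdots\to\bigoplus_{x\in X_{(a)}}H^{a+c}(k(x),A(a))\to\cdots\to\bigoplus_{x\in X_{(0)}}H^{c}(k(x),A)
\]
is exact in positive degrees for all smooth proper $X$ if and only if it is so for all smooth projective curves.
\end{coro}

Thus over a finite field the injectivity of \eqref{eq.BHN} already implies the prime-to-characteristic part of Kato's conjecture.

The second choice, $T(M)=(M\otimes A)_G$, needs no assumption on $k$. Its Kato homology is the group $KH^D_a(X,A)$ of \cite[Section 8]{KS}. Over a finite field this is again Kato's homology. Over a global field it is the homology of the cokernel of the restriction map from the global Kato complex to the local ones.

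\begin{coro}\label{cor.coinv}
Let $A$ be a finite $\Lam[G]$-module with dual $A^\vee=\Hom(A,\Lam)$. Then $KH^D_a(X,A)=0$ for all smooth proper $X$ and all $a>0$ if and only if
\begin{equation}\label{eq.Cheb}
H^1(C,A^\vee)\to\prod_{x\in C_{(0)}}H^1(k(x),A^\vee)
\end{equation}
is injective for every smooth projective curve $C$ over $k$. This holds for every $A$ when $k$ is the perfect closure of
\begin{itemize}
\item[(1)] a Hilbertian field,
\item[(2)] a Galois extension of a Hilbertian field which is not separably closed,
\item[(3)] a finite field, or a pseudo algebraically closed field such that every prime factor of $n$ divides the order of $G$.
\end{itemize}
\end{coro}

Case (1) covers $k_0(t)$ and $k_0((x,y))$ for an arbitrary field $k_0$. Case (2) covers the maximal solvable extension of $\Q$ and the field of totally real numbers.

Theorem \ref{thm.main.intro} comes from a statement over algebraically closed fields. The classes in $H^1(k(C),\Lam(1))$ with no residues are the $n$-torsion points of the Jacobian of $C$. In higher dimension Jacobians still account for all such classes.

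\begin{theo}\label{thm.structure.intro}
Let $F$ be a function field in $d\ge1$ variables over an algebraically closed field $k$. Let $v$ run over the valuations of $F/k$ with value group $\Z^d$, ordered lexicographically, and let $F_v$ be the henselization. Then the kernel of
\[
H^d(F,\Lam(d))\to\prod_vH^d(F_v,\Lam(d))
\]
is generated by the classes $\cor_{L/F}(q\cup\chi)$. Here $L/F$ is a finite extension, $C$ is a smooth projective connected curve with $k(C)\subset L$, and
\[
\chi\in H^1(C,\Lam(1)),\qquad q\in H^{d-1}(L,\Lam(d-1)).
\]
\end{theo}

\medskip

Let us place these results among earlier ones. Over finite fields the Hasse principle was first obtained for surfaces \cite{CTSS}, \cite{K}, and then in low degrees \cite{Sa}, \cite{CT}, \cite{JS}. Kerz and Saito treat all degrees over finite and global fields. Over a finitely generated field they treat divisible coefficients subject to a condition on weights \cite[Theorem 8.2]{KS}. Jannsen \cite[Theorem 0.7]{J} treats the constant coefficients $\Z/n$ over finitely generated fields. Both papers use Deligne's theorem for divisible coefficients and the Bloch--Kato conjecture to pass to finite ones. To my knowledge the criterion of Theorem \ref{thm.main.intro}, Theorem \ref{thm.structure.intro}, and cases (1) and (2) of Corollary \ref{cor.coinv} in this generality have not appeared in the literature.

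The scope of the paper has two limits. We say nothing about $p$-torsion in characteristic $p$. We also obtain no new case of the finiteness conjectures for motivic cohomology of arithmetic schemes, which motivate \cite{KS}.

\medskip

The proof runs as follows. By Gabber's alterations and pullback maps, it suffices to study the complement $U$ of a simple normal crossing divisor on a smooth projective variety of dimension $d$. An induction on the components of the divisor leaves only degree $d$. These reductions are adapted from \cite{JS} and \cite{KS}. At this point those papers use weights to show that the classes in $H^d(\ol U)$ with no iterated residues have trivial coinvariants. With finite coefficients this is false for a fixed $U$, and we show instead that such classes come from Jacobians at the generic point.

To do so we work over $\ol k$ and fibre $U$ over $\PP^1$. A class with no iterated residues becomes an everywhere locally trivial element of $H^1(\ol k(t),B)$, where $B$ is the top cohomology of the geometric generic fibre. If $B$ were a permutation module, this element would come from the Jacobians of coverings of $\PP^1$. By induction on $d$, the module $B$ is an extension of a permutation module by a part which itself comes from Jacobians. Since $\ol k(t)$ is Hilbertian, these Jacobians have points whose $n$-division points form a single Galois orbit, and we use such a point to remove that part (Proposition \ref{prop.split}). Division points are used here in the spirit of Kummer theory on abelian varieties \cite{Ri}, and the comparison with permutation modules is familiar from the theory of tori \cite{CTS}.

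\section{Homology Theory}\label{homology}

We keep the notation $k,G,n,\Lam$ of the introduction. A \emph{variety} is a reduced separated scheme of finite type over $k$, and $\ol X=X\otimes_k\ol k$. A \emph{module} is a discrete $\Lam[G]$-module. A \emph{permutation module} is one of the form $\Lam[\Sigma]$ for a finite $G$-set $\Sigma$. Cohomology is \'etale unless stated otherwise. We use proper base change, purity, Poincar\'e duality and the affine Lefschetz theorem from \cite{SGA4}.

For $X$ smooth of pure dimension $d$ put
\[
M(X)=H^d(\ol X,\Lam(d)),\qquad M(\eta_X)=\varinjlim_U M(U)=\bigoplus_{x\in X_{(d)}}M(x),
\]
where $U$ runs over the dense open subsets. The module $M(X)$ is finite. Fix a coefficient functor $T$; it commutes with all colimits. Classes from $M(X)$ have no residues on $X$, which gives a map
\[
\epsilon_X:T(M(X))\to KH_d(X,T)\subset T(M(\eta_X)).
\]

For $Z\subset X$ closed with complement $U$, the sequence $0\to C_*(Z)\to C_*(X)\to C_*(U)\to0$ splits equivariantly in each degree. We obtain the localization sequence
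\begin{equation}\label{eq.loc}
\cdots\to KH_a(Z,T)\to KH_a(X,T)\to KH_a(U,T)\xrightarrow{\partial}KH_{a-1}(Z,T)\to\cdots.
\end{equation}
If $Z$ is a smooth divisor, then $\partial\epsilon_U$ is, up to sign, the composite of $\epsilon_Z$ with the map induced by the residue $M(U)\to M(Z)$.

\begin{lem}\label{lem.low}
\begin{itemize}
\item[(1)] For $X$ smooth and projective, $KH_0(X,T)=T(\Lam[\pi_0(\ol X)])$.
\item[(2)] For a smooth affine curve $U$, $KH_0(U,T)=0$ and $\epsilon_U$ is surjective.
\end{itemize}
\end{lem}

\begin{proof}
We have $H_0(C_*(X))=\mathrm{CH}_0(\ol X)/n=\Lam[\pi_0(\ol X)]$, since the classes of degree zero on each component form a divisible group. For $U$ as in (2), the sequence $M(U)\to C_1(U)\to C_0(U)\to0$ is exact. Both claims now follow from the right exactness of $T$.
\end{proof}

\section{Log-Pairs and Residues}\label{logpairs}

\begin{defi}
A \emph{log-pair} $(X,Y;U)$ of dimension $d$ consists of a smooth projective variety $X$ of pure dimension $d$ and an ordered finite family of smooth divisors $Y_i$, such that each $Y_I=\bigcap_{i\in I}Y_i$ is smooth of pure codimension $|I|$. We allow $Y_I$ to be empty or disconnected. We write $Y=\bigcup Y_i$, $U=X-Y$ and $Y_\emptyset=X$.

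The \emph{strata} are the connected components of the $\ol Y_I$. The zero-dimensional strata are the \emph{corners}; they form a finite $G$-set $\Sigma$. The log-pair is \emph{ample} if its divisors are $Y_0,\dots,Y_r$ with $Y_0$ ample. In this case $U$ is affine.
\end{defi}

Let $j:\ol U\to\ol X$ be the inclusion. Purity gives
\begin{equation}\label{eq.purity}
R^qj_*\Lam(q)\cong\bigoplus_{|I|=q}\Lam_{\ol Y_I}.
\end{equation}
For $q=d$ we get a morphism of modules
\[
\rho:M(U)\to H^0(\ol X,R^dj_*\Lam(d))=\Lam[\Sigma].
\]
Its component at a corner is, up to sign, the iterated residue along the $d$ divisors through that corner, taken in any order. Put $N(U)=\Ker(\rho)$.

\begin{lem}\label{lem.Bertini}
Let $(X,Y;U)$ be a log-pair and $Z$ a finite set of closed points of $X$, none of which lies under a corner. There is a smooth ample divisor $Y_0\supset Z$ such that $(X,Y_0\cup Y;U-Y_0)$ is a log-pair.
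\end{lem}

\begin{proof}
The smallest stratum through a point over $Z$ has positive dimension. So we may prescribe that a hypersurface pass through that point transversally to this stratum, and hence to all strata containing it. If $k$ is infinite, the hypersurfaces of large degree through $Z$ form a linear system which is very ample on $X-Z$, and a general member has the required properties. If $k$ is finite, use Poonen's Bertini theorem with local conditions \cite[Theorem 1.3]{P}.
\end{proof}

We shall argue by induction on ample log-pairs. If $r\ge1$, put
\begin{equation}\label{eq.VW}
V=X-(Y_0\cup\dots\cup Y_{r-1}),\qquad W=V\cap Y_r,\qquad\text{so that } U=V-W.
\end{equation}
Then $V$ and $W$ belong to ample log-pairs on $X$ and on $Y_r$. Since $V$ is affine, $H^{d+1}(\ol V,\Lam(d))=0$, and the Gysin sequence
\begin{equation}\label{eq.Gysin}
M(V)\to M(U)\to M(W)\to0
\end{equation}
is exact.

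\begin{lem}\label{lem.res}
Let $(X,Y;U)$ be an ample log-pair. On each one-dimensional stratum $S\not\subset\ol Y_0$ choose a point $b_S\in S\cap\ol Y_0$, and let $\Sigma'$ be the set of corners other than the $b_S$. Then the projection $\rho':M(U)\to\Lam[\Sigma']$ of $\rho$ is surjective, and its kernel is $N(U)$.
\end{lem}

\begin{proof}
A corner on $\ol Y_0$ lies on exactly one such stratum $S$. Hence all corners on $S$ other than $b_S$ belong to $\Sigma'$. By the residue theorem on $S$, the component of $\rho$ at $b_S$ is a signed sum of the components at those corners. This proves the claim on the kernel.

We prove surjectivity by induction on $r$. Suppose $r=0$. The claim is trivial for $d=0$, it is the residue sequence of a curve for $d=1$, and there are no corners for $d\ge2$. For $r\ge1$ the set $\Sigma'$ is the disjoint union of the corresponding sets for $V$ and $W$. Classes from $M(V)$ have residue zero at the corners on $\ol Y_r$, so the claim follows from \eqref{eq.Gysin}.
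\end{proof}

\section{Classes Coming from Curves}\label{curves}

\begin{defi}
For a function field $F$ in $d\ge1$ variables over $\ol k$, let $I(F)\subset H^d(F,\Lam(d))$ be the subgroup generated by the classes $\cor_{L/F}(q\cup\chi)$ of Theorem \ref{thm.structure.intro}. For $X$ smooth over $k$ of pure dimension $d\ge1$, let $I(X)\subset M(\eta_X)$ be the sum of these groups over the components of $\ol X$.
\end{defi}

For a smooth projective curve $C$ with Jacobian $J$, Kummer theory gives
\[
M(C)=J(\ol k)[n]\ \subset\ M(\eta_C)=(k(C)\otimes_k\ol k)^\times/n.
\]

\begin{lem}\label{lem.phi}
Every finite subset of $I(X)$ is contained in $\varphi(M(C))$ for some smooth projective curve $C$ over $k$ and some morphism of modules $\varphi:M(\eta_C)\to M(\eta_X)$.
\end{lem}

\begin{proof}
Taking disjoint unions of curves, we reduce to a single class $\cor_{L/F}(q\cup\chi)$, with $\chi$ on a curve $C_0$ over $\ol k$. The formula $\psi\mapsto\cor_{L/F}(q\cup\psi)$ defines a homomorphism
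\[
\varphi_0:H^1(\ol k(C_0),\Lam(1))\to M(\eta_X).
\]
The data $F,L,C_0,q$ and the embeddings descend to a finite extension $k_1$ of $k$, so $\varphi_0$ is equivariant for $G_{k_1}$. Let $C$ be the model of $C_0$ over $k_1$, viewed as a curve over $k$. Then $M(\eta_C)$ is induced from the source of $\varphi_0$, and $\varphi_0$ extends to the required $\varphi$.
\end{proof}

For the rest of this section let $k$ be the perfect closure of a Hilbertian field. We use the following property.

\medskip\noindent
{\bf (H)}\ If $V'\to V$ is a finite \'etale covering of smooth connected varieties of positive dimension, then some closed point of $V$ has a connected fibre.

\medskip\noindent
Indeed, after shrinking, $V$ is finite \'etale over an open subset of an affine space. The composite covering descends to the Hilbertian field, so it has a connected fibre over some rational point. Take the point of $V$ above it.

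\begin{lem}\label{lem.orbit}
Let $C$ be a smooth projective curve over $k$, and $H\subset G$ an open normal subgroup. There are an open subgroup $G'$ with $G'H=G$ and an element $m\in M(\eta_C)$ such that
\[
G'm=(G'\cap H)m=m+M(C).
\]
\end{lem}

\begin{proof}
Let $D$ be a divisor on $\ol C$ of degree zero on each component. The classes in $M(\eta_C)$ of the functions $f$ with $\mathrm{div}(f)=D-nD'$, for some $D'$, form a coset of $M(C)$. The map $f\mapsto[D']$ identifies this coset with the set of $n$-division points of $[D]\in J(\ol k)$, compatibly with the stabilizer of $D$ in $G$.

Let $C_i$ be the components of $\ol C$, and let $V$ be the natural $k$-form of $\prod_i(C_i\times C_i)$. Map $V$ to $J$ by $(x_i,y_i)_i\mapsto[\sum_i(x_i-y_i)]$, and let $V'\to V$ be the pullback of multiplication by $n$. The variety $V'$ is geometrically connected, because the fundamental group of each $C_i$ surjects onto that of its Jacobian. So $V'\otimes_kk_H$ is connected, where $k_H$ is the fixed field of $H$.

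By {\bf (H)} it has a connected fibre over some closed point of $V$. Choose a geometric point above this closed point. Let $G'$ be its stabilizer and $D$ the corresponding divisor. Then $G'$ acts transitively on the product of $G/H$ with the coset attached to $D$. Any $m$ in that coset has the stated property.
\end{proof}

Since $\Lam$ is self-injective, the extensions of a finite module $B$ by the trivial module $\Lam$ are classified by $\Ext^1(B,\Lam)=H^1(G,B^\vee)$. Let $M$ be any module. A \emph{compatible system on $M$} assigns a class $\xi_B\in\Ext^1(B,\Lam)$ to each morphism $B\to M$ with $B$ finite, in a way which commutes with pullback.

\begin{prop}\label{prop.split}
Let $X$ be smooth over $k$ of pure dimension $\ge1$, and let $\xi$ be a compatible system on $M(\eta_X)$ such that $\xi_P=0$ for all permutation modules $P\to M(\eta_X)$. Let $\iota:B\to M(\eta_X)$ be a morphism with $B$ finite. Suppose that there is an exact sequence of modules
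\[
0\to N\to B\to\Lam[\Sigma]\to0
\]
with $\iota(N)\subset I(X)$. Then $\xi_B=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem.phi} we have $\iota(N)\subset\varphi(M(C))$ for suitable $C$ and $\varphi$. Replacing $B$ by its pushout along $N\to\varphi(M(C))$, we may assume that $\iota$ identifies $N$ with $\varphi(M(C))$.

Let $E\to B$ be an extension with class $\xi_B$, and let $H$ be an open normal subgroup acting trivially on $E$. By Lemma \ref{lem.orbit} and an application of $\varphi$, we find $G'$ with $G'H=G$ and $m\in M(\eta_X)$ such that
\begin{equation}\label{eq.orbit}
G'm=(G'\cap H)m=m+N.
\end{equation}
Choose a finite submodule $B'\subset M(\eta_X)$ containing $\iota(B)$ and $m$, and an extension $E'\to B'$ with class $\xi_{B'}$. We identify $E$ with $E'\times_{B'}B$. The pullback of $E'$ to the permutation module $\Lam[B']$ splits. Hence $E'\to B'$ has an equivariant set-theoretic section $s$.

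For $u\in m+N$ define a set-theoretic section of $E\to B$ by
\[
\sigma_u(b)=\big(s(u+\iota b)-s(u),\,b\big).
\]
For $g\in G'$ we have $g\sigma_u(b)=\sigma_{gu}(gb)$. The group $G'\cap H$ acts trivially on $E$ and $B$, and transitively on $m+N$ by \eqref{eq.orbit}. Therefore $\sigma=\sigma_u$ does not depend on $u$. It follows that $\sigma$ is equivariant for $G'$, and so for $G=G'H$. It also follows that for $y\in N$ and $b\in B$,
\[
\sigma(b+y)=\sigma_{m+y}(b)+\sigma_m(y)=\sigma(b)+\sigma(y).
\]

Thus $\sigma(N)$ is a submodule of $E$ mapping isomorphically onto $N$. The quotient $E/\sigma(N)$ is an extension of $\Lam[\Sigma]$ by $\Lam$, and its pullback to $B$ is $E$. The map $\sigma$ induces an equivariant set-theoretic section of $E/\sigma(N)\to\Lam[\Sigma]$. Restricting this section to the basis $\Sigma$ and extending linearly, we obtain a splitting. Hence $E$ splits.
\end{proof}

\section{The Structure Theorem}\label{structure}

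In this section $k$ is algebraically closed. We fix an isomorphism $\Lam\cong\Lam(1)$ and omit the twists.

\begin{theo}\label{thm.structure}
Let $(X,Y;U)$ be a log-pair of dimension $d\ge1$. The image of $N(U)$ in $M(\eta_X)$ is contained in $I(X)$.
\end{theo}

\begin{proof}
We use induction on $d$, for all algebraically closed fields at once. For $d=1$ we have $N(U)=M(X)$, and there is nothing to prove. Let $d\ge2$. We may assume $X$ connected, with function field $F$. Fix $\alpha\in N(U)$.

\medskip
{\bf Step 1: A pencil.}
Choose a pencil of hyperplane sections whose axis and general member are transversal to all strata. Let $A\subset X$ be its base locus. It gives an affine morphism $t:X-A\to\PP^1$. Put $K=k(t)$.

The generic member $X_K$ is smooth, projective and geometrically connected of dimension $d-1$. With the ample divisor $A_K$ and the divisors cut out by the $Y_i$, it forms an ample log-pair over the perfect closure of $K$. The open part $U_K$ of this log-pair is the generic fibre of $U-A$. Put
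\[
B=H^{d-1}(U_{\ol K},\Lam),\qquad M=H^{d-1}(F\otimes_K\ol K,\Lam),
\]
and let $\iota:B\to M$ be the restriction.

The corners on $A_K$ are defined over $k$, so $G_K$ fixes them. Lemma \ref{lem.res} therefore gives an exact sequence of $G_K$-modules
\begin{equation}\label{eq.B}
0\to N\to B\to\Lam[\Sigma']\to0,
\end{equation}
where $N=N(U_K)$. By induction, $\iota(N)\subset I(X_K)$.

We have $\mathrm{cd}(K)\le1$, and the cohomology of $U_{\ol K}$ and of $F\otimes_K\ol K$ vanishes above degree $d-1$. The Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq.HS}
H^d(U_K,\Lam)=H^1(K,B),\qquad H^d(F,\Lam)=H^1(K,M).
\end{equation}
The same holds over any separable algebraic extension of $K$. Let $c\in H^1(K,B)$ be the restriction of $\alpha$.

\medskip
{\bf Step 2: The class $c$ is locally trivial.}
Let $v\in\PP^1(k)$, and let $O_v$ be the henselization of the local ring, with fraction field $K_v$. For a stratum $S$ write $S_{(v)}=(S-A)\times_{\PP^1}\mathrm{Spec}(O_v)$. We claim that
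\begin{equation}\label{eq.vanish}
H^e(S_{(v)},\Lam)=0\qquad\text{if }e=\dim(S)\ge1.
\end{equation}
The blow-up of $S$ along $S\cap A$ is proper over $\PP^1$, and it is smooth over $\PP^1$ along its exceptional divisor $(S\cap A)\times\PP^1$. By relative purity and proper base change, the group in \eqref{eq.vanish} equals $H^e$ of the fibre of $S-A$ over $v$. Since $S$ lies in no member of the pencil, this fibre is affine of dimension $e-1$. This proves \eqref{eq.vanish}.

Let $j:U\to X$ be the inclusion. As $\rho(\alpha)=0$, the class $\alpha$ lifts to $H^d(X,\tau_{\le d-1}Rj_*\Lam)$. By \eqref{eq.purity} and \eqref{eq.vanish},
\[
H^d(X_{(v)},\tau_{\le d-1}Rj_*\Lam)=0.
\]
So $\alpha$ vanishes on $U_{K_v}$, which means that $c$ vanishes in $H^1(K_v,B)$. Consequently $c$ lies in the image of $H^1_c(V,B)$ for every sufficiently small dense open $V\subset\PP^1$.

\medskip
{\bf Step 3: Duality.}
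Let $\lambda:H^d(F,\Lam)\to\Lam$ be a homomorphism which kills $I(F)$. It suffices to show that $\lambda$ kills the image of $\alpha$.

Let $B'\to M$ be a morphism with $B'$ finite, and choose a dense affine open $V\subset\PP^1$ over which $B'$ is unramified. By Poincar\'e duality on $V$, the composite
\begin{equation}\label{eq.functional}
H^1_c(V,B')\to H^1(K,B')\to H^1(K,M)\xrightarrow{\lambda}\Lam
\end{equation}
defines a class
\[
\xi_{B'}\in H^1(V,B'^\vee)\subset H^1(K,B'^\vee)=\Ext^1(B',\Lam).
\]
This class does not depend on $V$, and the $\xi_{B'}$ form a compatible system on $M$.

We check that $\xi_P=0$ for a permutation module $P\to M$. We may assume $P=\Lam[G_K/G_{K'}]$, where $K'=k(C)$ is a finite separable extension of $K$ and $C$ is smooth and projective. The morphism $P\to M$ is given by an element of $M^{G_{K'}}$. Since $\mathrm{cd}(K')\le1$, this element lifts to a class $q\in H^{d-1}(L,\Lam)$, where $L=F\otimes_KK'$.

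By Shapiro's lemma $H^1(K,P)=H^1(K',\Lam)$, and the image of $H^1_c(V,P)$ lies in $H^1(C,\Lam)$. Under \eqref{eq.HS}, the map $H^1(K,P)\to H^1(K,M)$ is $\chi\mapsto\pm\cor_{L/F}(q\cup\chi)$. So the image of $H^1_c(V,P)$ in $H^d(F,\Lam)$ lies in $I(F)$, and $\xi_P=0$.

The field $K=k(t)$ is Hilbertian. Proposition \ref{prop.split}, applied to \eqref{eq.B} over the perfect closure of $K$, gives $\xi_B=0$. Thus \eqref{eq.functional} vanishes for $B'=B$. By Step 2, $\lambda$ kills the image of $\alpha$.
\end{proof}

To pass from log-pairs to arbitrary varieties we use the following form of Gabber's theorem \cite[Expos\'e X, Theorem 2.1]{ILO}.

\begin{theo}[Gabber]\label{thm.Gabber}
Let $X$ be an irreducible proper variety over a perfect field, $U\subset X$ a dense open subset, and $\ell$ a prime invertible in the field. There are a log-pair $(X',Y';U')$ with $X'$ connected, and a surjective generically finite morphism $f:X'\to X$ of degree prime to $\ell$, such that $U'=f^{-1}(U)$.
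\end{theo}

\begin{proof}[Proof of Theorem \ref{thm.structure.intro}]
The restriction of $\cor_{L/F}(q\cup\chi)$ to $F_v$ is a sum of corestrictions from the fields $L_w$ with $w\mid v$. The valuation ring of $L_w$ is henselian with residue field $k$, and its spectrum maps to $C$ by properness. So $\chi$ vanishes over $L_w$, and $I(F)$ lies in the kernel.

Conversely let $\alpha$ lie in the kernel. We may assume that $n$ is a power of a prime $\ell$. Extend $\alpha$ to an open subset $U$ of a projective model of $F$, take $f$ as in Theorem \ref{thm.Gabber}, and put $L=k(X')$. The divisors through a corner define a valuation $w$ of $L$ with value group $\Z^d$, and the iterated residue factors through $H^d(L_w,\Lam)$. The restriction of $w$ to $F$ is one of the valuations $v$. Hence $f^*\alpha\in N(U')$. By Theorem \ref{thm.structure} its image lies in $I(L)$. Taking the corestriction gives $[L:F]\alpha\in I(F)$, and so $\alpha\in I(F)$.
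\end{proof}

\section{Pullback Map}\label{pullback}

We return to an arbitrary perfect field $k$ and a coefficient functor $T$. The following argument is that of \cite[Section 5]{KS}, applied to a suitable cycle module.

\begin{prop}\label{prop.PB}
Let $f:X'\to X$ be a proper surjective morphism of smooth connected varieties of dimension $d$. There are maps $f^*:KH_a(X,T)\to KH_a(X',T)$ such that:
\begin{itemize}
\item[(1)] they commute with restriction to open subsets of $X$;
\item[(2)] for $a=d$, the map $f^*$ is induced by the restriction $M(\eta_X)\to M(\eta_{X'})$;
\item[(3)] the kernel of $f^*$ is killed by $\deg(f)$.
\end{itemize}
\end{prop}

\begin{proof}
Galois cohomology is a cycle module in the sense of Rost \cite{R}. Hence so is $E\mapsto\bigoplus_qH^q(E\otimes_k\ol k,\Lam(q))$ on finitely generated extensions $E$ of $k$, and its structure maps are $G$-equivariant. The axioms of a cycle module consist of identities between these maps and of the requirement that the total residue map take values in a direct sum. Both are preserved by $T$. So
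\[
\mathcal A_q(E)=T\big(H^q(E\otimes_k\ol k,\Lam(q))\big)
\]
is a cycle module over $k$, and $T(C_*(X))$ is a graded piece of its cycle complex.

On a smooth variety the cycle complex is a flasque Zariski resolution of the sheaf of unramified elements \cite[Theorem 6.1, Corollary 6.5]{R}. Let $\mathcal A_X$ denote this sheaf in degree $q=d$. It is a subsheaf of the constant sheaf $\mathcal A_d(k(X))$, and
\[
KH_a(X,T)=H^{d-a}_{\mathrm{Zar}}(X,\mathcal A_X).
\]
By \cite[Section 12]{R}, restriction from $k(X)$ to $k(X')$ induces a map $\mathcal A_X\to f_*\mathcal A_{X'}$. This defines $f^*$, with properties (1) and (2).

Pushforward of cycle complexes gives a morphism $Rf_*\mathcal A_{X'}\to\mathcal A_X$. The composite $\mathcal A_X\to Rf_*\mathcal A_{X'}\to\mathcal A_X$ is multiplication by $\deg(f)$ on the generic stalk, and hence everywhere. This proves (3).
\end{proof}

\section{Main Theorem}\label{main}

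We now prove Theorem \ref{thm.main.intro}. Only the implication from (a) to (b) needs an argument, so we assume (a) throughout this section. We omit $T$ from the notation for Kato homology.

\begin{prop}\label{prop.top}
Let $(X,Y;U)$ be a log-pair of dimension $d\ge2$. If $\alpha\in KH_d(X)\subset T(M(\eta_X))$ is the image of an element $\beta\in T(M(U))$, then $\alpha=0$.
\end{prop}

\begin{proof}
We first shrink $U$ so that $\beta$ comes from $T(N(U))$. Let $\Sigma$ be the set of corners of $(X,Y;U)$, and let $S$ run over the curves $Y_I$ with $|I|=d-1$. Write $S^\circ$ for the complement of the corners in $S$.

The iterated residue of $\beta$ in $T(M(S^\circ))$ vanishes in $T(M(\eta_S))$, because the residues of $\alpha$ along all divisors are zero. It therefore vanishes in $T(M(S^\circ-Z))$ for some finite set $Z$ of closed points on the curves $S^\circ$.

Each corner $x$ on $\ol S$ is linearly equivalent to a divisor $\delta_S(x)$ which is supported on $\ol{S^\circ}$ and fixed by the stabilizer of $x$. We choose these divisors $G$-equivariantly and enlarge $Z$ to contain their supports. Take $Y_0\supset Z$ as in Lemma \ref{lem.Bertini}, and put $U'=U-Y_0$.

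Let $P_S$ be the module of divisors on $\ol S$ with coefficients in $\Lam$, of degree zero on each component, and supported on $\Sigma\cup\ol Y_0$. Let $P_S^0$ be the submodule of those supported on $\ol Y_0$. Replacing each $x\in\Sigma$ by $\delta_S(x)$ defines an equivariant retraction $\pi_S:P_S\to P_S^0$. Consider the iterated residues
\[
r_S:M(U')\to M(S^\circ-Y_0)\to P_S,\qquad \rho_\Sigma:M(U')\to\Lam[\Sigma].
\]
We claim that the sequence
\begin{equation}\label{eq.theta}
0\to N(U')\to M(U')\xrightarrow{\ \theta\ }\Lam[\Sigma]\oplus\bigoplus_SP_S^0\to0,\qquad\theta=(\rho_\Sigma,(\pi_Sr_S)_S),
\end{equation}
is exact. By Lemma \ref{lem.res}, $\rho_\Sigma$ is surjective, and the maps $r_S$ send $\Ker(\rho_\Sigma)$ onto $\bigoplus_SP_S^0$ with kernel $N(U')$. Since $\pi_Sr_S=r_S$ on $\Ker(\rho_\Sigma)$, the claim follows.

Let $\beta'\in T(M(U'))$ be the restriction of $\beta$. By the choice of $Z$ we have $T(r_S)(\beta')=0$ for all $S$. The map $\theta$ factors through $(r_S)_S$ as a morphism of modules, because the residues at the corners in $\ol Y_I$, $|I|=d$, can be read off on any one of the curves $S$ containing $Y_I$. Hence $T(\theta)(\beta')=0$. By \eqref{eq.theta} and right exactness, $\beta'$ comes from $T(N(U'))$.

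By Theorem \ref{thm.structure} and Lemma \ref{lem.phi}, the image of $N(U')$ in $M(\eta_X)$ is contained in $N_1=\varphi(M(C))$, for a smooth projective curve $C$ and a morphism $\varphi:M(\eta_C)\to M(\eta_X)$. So $\alpha$ comes from $T(N_1)$. As $T(M(C))\to T(N_1)$ is surjective, $\alpha$ lies in the image of the composite
\[
T(M(C))\to T(M(\eta_C))\xrightarrow{T(\varphi)}T(M(\eta_X)).
\]
The first map takes values in $KH_1(C)$, which is zero by (a).
\end{proof}

For the lower degrees we use induction on the following statement.

\medskip\noindent
$\mathbf{KC}(d)$:\ $KH_a(X)=0$ for all $a>0$ and all smooth proper $X$ with $\dim(X)\le d$.

\begin{lem}\label{lem.Lefschetz}
Assume $\mathbf{KC}(d-1)$, and let $(X,Y;U)$ be an ample log-pair of dimension $e$.
\begin{itemize}
\item[(1)] If $e<d$, then $KH_a(U)=0$ for $a\ne e$, and $\epsilon_U$ is surjective.
\item[(2)] If $e=d$, then $KH_a(X)\to KH_a(U)$ is injective for $a>0$.
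\end{itemize}
\end{lem}

\begin{proof}
(1) The case $e=0$ is trivial, and $e=1$ is Lemma \ref{lem.low}(2). Let $e\ge2$ and use induction on $r$. If $r=0$, then $\pi_0(\ol Y_0)=\pi_0(\ol X)$. By Lemma \ref{lem.low}(1) and $\mathbf{KC}(d-1)$, the map $KH_a(Y_0)\to KH_a(X)$ is bijective for all $a$, so $KH_a(U)=0$ for all $a$.

If $r\ge1$, take $V$ and $W$ as in \eqref{eq.VW}. The exact sequence
\[
KH_a(V)\to KH_a(U)\to KH_{a-1}(W)
\]
gives the vanishing for $a\ne e$. By \eqref{eq.Gysin}, the map $T(M(U))\to T(M(W))$ is surjective. So the surjectivity of $\epsilon_V$ and $\epsilon_W$ implies that of $\epsilon_U$.

(2) For $r=0$ this follows from $KH_a(Y_0)=0$. For $r\ge1$ it suffices, by induction, to show that $KH_a(V)\to KH_a(U)$ is injective. By \eqref{eq.loc} this amounts to the surjectivity of $\partial:KH_{a+1}(U)\to KH_a(W)$. By (1) the target is zero unless $a=d-1$. In that case $\partial\epsilon_U$ is surjective, by \eqref{eq.Gysin} and the surjectivity of $\epsilon_W$.
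\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main.intro}]
Decomposing into primary parts, we may assume that $n$ is a power of a prime $\ell$. The statement $\mathbf{KC}(1)$ is (a). Let $d\ge2$ and assume $\mathbf{KC}(d-1)$. Let $X$ be smooth, proper and connected of dimension $d$, and let $\alpha\in KH_a(X)$ with $0<a\le d$.

If $a<d$, choose a dense open $U\subset X$ disjoint from the support of a cycle representing $\alpha$. If $a=d$, choose $U$ such that $\alpha$ comes from $T(M(U))$. Take $(X',Y';U')$ and $f:X'\to X$ as in Theorem \ref{thm.Gabber}.

Suppose $a=d$. By Proposition \ref{prop.PB}(2), $f^*\alpha$ comes from $T(M(U'))$, so it is zero by Proposition \ref{prop.top}. Suppose $a<d$. By Proposition \ref{prop.PB}(1), $f^*\alpha$ vanishes on $U'$. Adding an ample divisor by Lemma \ref{lem.Bertini} and applying Lemma \ref{lem.Lefschetz}(2), we again get $f^*\alpha=0$.

In both cases $\alpha$ is killed by $n$ and by $\deg(f)$, which is prime to $\ell$. Hence $\alpha=0$, and $\mathbf{KC}(d)$ holds.
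\end{proof}

\section{Application to Kato Complexes}\label{application}

Let $A$ be a finite module. Cohomology in the top degree is right exact in the coefficients, so for $x\in X_{(a)}$ we have
\[
M(x)\otimes A=H^a(k(x)\otimes_k\ol k,A(a)).
\]

\begin{proof}[Proof of Corollary \ref{cor.cd}]
By the assumption on $k$, the functor $T(M)=H^c(k,M\otimes A)$ is a coefficient functor. The Hochschild--Serre spectral sequence gives $T(M(x))=H^{a+c}(k(x),A(a))$, compatibly with residues up to sign. Apply Theorem \ref{thm.main.intro}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.coinv}]
Take $T(M)=(M\otimes A)_G$. The identification of $KH_a(X,T)$ with $KH^D_a(X,A)$ is given by \cite[Lemma 1.7]{KS} and \cite{JSS}. Put $B=A^\vee$.

Let $C$ be a smooth projective connected curve, $Z$ a non-empty finite set of closed points, and $U=C-Z$. By Poincar\'e duality $T(M(U))$ is dual to $H^1_c(\ol U,B)^G=H^1_c(U,B)$. The residue map $T(M(U))\to T(M(Z))$ is dual to the first arrow in the exact sequence
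\[
H^0(Z,B)\to H^1_c(U,B)\to H^1(C,B)\to H^1(Z,B).
\]
Passing to the limit over $Z$, we see that the dual of $KH_1(C,T)$ is the kernel of \eqref{eq.Cheb}. The first assertion now follows from Theorem \ref{thm.main.intro}.

Let $\zeta$ lie in that kernel, and let $k_C$ be the field of constants of $C$. We show that $\zeta=0$ in each case.

\medskip
{\bf Case (1):} The class $\zeta$ is inflated from a finite quotient $\Gamma$ of $\pi_1(C)$ through which the action on $B$ factors. By {\bf (H)}, the Galois group of some closed point surjects onto $\Gamma$. Inflation is injective on $H^1$, so $\zeta=0$.

\medskip
{\bf Case (2):} By Weissauer's theorem \cite[Theorem 13.9.1]{FJ}, every proper finite separable extension of a Galois extension of a Hilbertian field is Hilbertian. So Case (1) applies over every proper finite extension of $k$. We may therefore assume $k_C=k$. Then $\zeta$ comes from a class in $H^1(G,B)$ which vanishes on every proper open subgroup.

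Choose a proper open normal subgroup $H$, acting trivially on $B$, such that this class is inflated from $G/H$. If $\zeta\ne0$, then no proper open subgroup of $G$ surjects onto $G/H$. Hence $H$ lies in the Frattini subgroup of $G$, which is pronilpotent. But $H$ is the absolute Galois group of a Hilbertian field, and so it has $S_3$ as a quotient. This is a contradiction.

\medskip
{\bf Case (3):} Suppose that $\zeta$ is non-zero on $\ol C$. Over a sufficiently large finite extension $k'$ of $k_C$, it is a homomorphism $\pi_1(C\otimes_{k_C}k')\to B$ with the same image as its restriction to the geometric fundamental group. A quotient of this image of prime order $\ell$ defines a geometrically connected \'etale $\Z/\ell$-covering in which every closed point splits.

For finite $k$ this contradicts Chebotarev's theorem. If $k$ is pseudo algebraically closed, then so are its finite extensions, and $G$ is torsion free \cite[Chapter 11]{FJ}. Enlarging $k'$, we find a non-trivial character $G_{k'}\to\Z/\ell$. The twist of the covering by this character has a $k'$-point, and the image of this point in the curve does not split. This is again a contradiction.

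Hence $\zeta$ comes from $H^1(k_C,B)$. For both kinds of fields $C$ has a zero-cycle of degree one over $k_C$. Restriction and corestriction then give $\zeta=0$.
\end{proof}

\begin{rem}
The criterion also accounts for the failures mentioned in the introduction. Let $A=\Lam\ne0$. Over $\mathbb C$, the map \eqref{eq.Cheb} has a kernel for every curve of positive genus. Over $\mathbb R$, for $n$ even, the quadratic character of $\mathbb R$ lies in the kernel for the conic without real points. Over $\Q_p$, every closed point of a Tate curve splits in the covering $\mathbb G_m/q^{n\Z}\to\mathbb G_m/q^{\Z}$. By Theorem \ref{thm.main.intro}, whenever the Hasse principle fails over a field, it already fails for a curve.
\end{rem}

\end{document}
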